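\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,times}
\usepackage{enumerate}

\title[Lattices and surface homeomorphism groups]{Higher rank lattices and the large scale geometry of surface homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dep}{dep}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
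\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group with finite center and real rank at least two, and let $S$ be a compact orientable surface. We prove that every homomorphism $\Gamma\to\Homeo_0(S)$ grows sublinearly in the fragmentation norm, and so is never a quasi-isometric embedding. For the torus we assume that $H^2(\Gamma;\R)=0$. No regularity or invariant measure is required, and $\Gamma$ may be cocompact. The method also gives a finitely generated, torsion-free group of homeomorphisms of the annulus that has no quasi-isometric, isomorphic embedding in the homeomorphism group of the annulus. This answers a question of Mann and Rosendal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to prove a large scale form of Zimmer's conjecture for homeomorphisms of surfaces. By a \emph{higher rank lattice} we mean a lattice in a connected simple Lie group with finite center and real rank at least two. The Zimmer program predicts that such a group has very few actions on manifolds of low dimension. For diffeomorphisms this is now well understood, through work of L. Polterovich \cite{Po} and J. Franks and M. Handel \cite{FH} on surfaces, and of A. Brown, D. Fisher and S. Hurtado \cite{BFH1, BFH2} in general. For homeomorphisms there is no derivative cocycle to work with. The case of dimension one was settled by B. Deroin and S. Hurtado \cite{DH}, following \'E. Ghys \cite{Gh}, while the case of surfaces remains open.

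K. Mann and C. Rosendal \cite{MR} showed that, for a compact manifold $M$, the group $\Homeo_0(M)$ has a canonical quasi-isometry type, represented by the \emph{fragmentation norm} $\norm\cdot$. They proposed approaching the $C^0$ Zimmer program by asking which homomorphisms into $\Homeo_0(M)$ are quasi-isometric embeddings, beginning with surfaces. Here we carry this out for the groups at the center of the Zimmer program.
\bigskip

\noindent\textbf{Lattices acting on surfaces.}
Write $|\gamma|$ for the word length in a finitely generated group. Any homomorphism $\rho$ into $\Homeo_0(M)$ satisfies $\norm{\rho(\gamma)}\leqslant C|\gamma|$. Our main result is that, for lattices acting on surfaces, linear growth does not occur along any sequence of elements.

\begin{thm}\label{main thm}
Let $\Gamma$ be a higher rank lattice and $S$ a compact, connected, orientable surface with infinite fundamental group. If $S$ is the torus, assume also that $H^2(\Gamma;\R)=0$. Then every homomorphism $\rho\colon\Gamma\to\Homeo_0(S)$ satisfies
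$$
\lim_{|\gamma|\to\infty}\frac{\norm{\rho(\gamma)}}{|\gamma|}=0.
$$
In particular, $\Gamma$ has no quasi-isometric, isomorphic embedding in $\Homeo_0(S)$.
\end{thm}

The sphere and the disc are omitted only because their homeomorphism groups are bounded \cite{MR}. The hypothesis for the torus holds whenever the ambient group has rank at least three and is not of Hermitian type, for instance for all lattices in $\SL_n(\R)$ with $n\geqslant4$ (see \cite{BS}). We have not been able to remove it. Dimension two cannot be replaced by dimension three, since every lattice in $\SL_3(\R)$ embeds quasi-isometrically in $\Homeo_0(\S^2\times\S^1)$; see Example \ref{dim3 ex}.

Applied to the powers of one element, the theorem says that lattice actions have trivial rotation theory.

\begin{cor}
In the setting of Theorem \ref{main thm}, let $\gamma\in\Gamma$. If $S$ is the annulus or the torus, the rotation set of $\rho(\gamma)$ is a single point. If $S$ has negative Euler characteristic, the homological rotation set of $\rho(\gamma)$ is $\{0\}$ and all its periodic orbits are contractible.
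\end{cor}

The closest earlier result that we know comes from T. Haettel's theorem \cite{Ha}, which implies that $\Gamma$ has no loxodromic elements on the fine curve graph of \cite{BHW}. That graph does not see homeomorphisms supported in an annulus, although these can already have linear growth in $\Homeo_0(S)$. On the other hand, Theorem \ref{main thm} falls short of the $C^0$ Zimmer conjecture itself, as we do not show that $\rho$ has finite image.
\bigskip

\noindent\textbf{Groups that act but do not embed quasi-isometrically.}
It is shown in \cite{MR} that $\Z\ltimes\R$ acts faithfully on the closed annulus $\A$ but has no continuous quasi-isometric embedding in $\Homeo_0(\A)$. The authors ask for a finitely generated, torsion-free example. Our argument for lattices uses only a flat and its finite symmetry group, and so provides one.

\begin{thm}\label{abelian thm}
Let $\Gamma$ contain $\Z^r$ as a normal subgroup of finite index. If $\Gamma$ has a quasi-isometric, isomorphic embedding in $\Homeo_0(\A)$, then the square of every element of $\Gamma$ centralizes $\Z^r$.

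In particular, the group $\Z^2\rtimes\Z$ with monodromy of order three is a torsion-free subgroup of $\Homeo_0(\A)$ admitting no such embedding.
\end{thm}
\medskip

\noindent\textbf{Outline of the proof.}
As in \cite{BFH1, BFH2}, we first show that linear growth is detected by a measure that is invariant along typical flats (Section \ref{growth sec}). The Weyl group permutes such measures. Thus, if some points of $S$ move at linear speed, then other points move at linear speed in response to independent directions of the flat. In place of smooth ergodic theory, we use the fact that these points cannot collide.

On the annulus, a relation in the braid group on three strands forces the moving points to be ordered from top to bottom, and this order is incompatible with the Weyl symmetry (Section \ref{annulus sec}). In higher genus, the moving points must follow a geodesic lamination. We use this to construct an invariant continuum and then, by prime ends and \cite{DH}, enough global fixed points to confine all motion to annuli (Section \ref{genus sec}). The torus is reduced to higher genus in Section \ref{torus sec}.


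\section{Preliminaries}\label{prelim sec}

\subsection{The fragmentation norm}

Fix a finite cover of $S$ by discs and half-discs. The norm $\norm f$ of $f\in\Homeo_0(S)$ is the least number of homeomorphisms, each supported in a member of the cover, whose product is $f$. We use it through the following theorem of E. Militon.

\begin{thm}[Militon \cite{Mi}]\label{militon thm}
Let $S$ be a compact, connected, orientable surface other than the sphere and the disc, and let $D$ be a compact fundamental domain in its Riemannian universal cover. There is $C\geqslant1$ such that, for all $f\in\Homeo_0(S)$ and all lifts $\tilde f$,
$$
C\inv\diam\tilde f(D)-C\leqslant\norm f\leqslant C\diam\tilde f(D)+C.
$$
\end{thm}

We will usually suppress $\rho$ from the notation. Choose an isotopy from the identity to each generator of $\Gamma$. By concatenation, each $\gamma\in\Gamma$ is then joined to the identity by an isotopy whose lift moves points a distance $O(|\gamma|)$.

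\subsection{Flats}

The following notion lets us treat lattices and virtually abelian groups together.

\begin{defi}
A \emph{flat} in a finitely generated group $\Gamma$ consists of
\begin{enumerate}[(i)]
\item a group $H$ with a normal subgroup $V\cong\Z^r$ of finite index,
\item a measure preserving action of $H$ on a standard probability space $(\Omega,m)$, such that $V$ acts ergodically, and
\item a measurable map $c\colon H\times\Omega\to\Gamma$ with $c(h'h,\omega)=c(h',h\omega)c(h,\omega)$, such that $|c(h,\cdot)|\in L^p(m)$ for all $h\in H$ and $p<\infty$.
\end{enumerate}
\end{defi}

We write $V$ additively and set $V^*=\Hom(V,\R)$. The finite group $H/V$ acts on $V^*$ by $(h\chi)(t)=\chi(h\inv th)$, and we fix invariant Euclidean norms on $V\otimes\R$ and $V^*$.

If $\Gamma$ acts on a standard Borel space $Z$, then $H$ acts on $\Omega\times Z$ by $h(\omega,x)=(h\omega,c(h,\omega)x)$. Let $\E(Z)$ be the set of $V$-invariant, $V$-ergodic probability measures on $\Omega\times Z$ that project to $m$. This set is permuted by $H/V$. Each $\mu\in\E(Z)$ disintegrates over $\Omega$ into measures $\mu^\omega$ on $Z$. For $\mu,\mu'\in\E(Z)$, the phrase \emph{almost every pair} refers to the $V$-invariant measure $\int\mu^\omega\times\mu'^\omega\,dm$ on $\Omega\times Z\times Z$, and similarly for triples. These fiber products need not be ergodic.

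We need two facts about a probability preserving action of $V$ on a space $X$.
\begin{enumerate}
\item[(E1)] If $u\in L^p(X)$ for some $p>r$, then $u(tx)=o(|t|)$ for almost every $x$. This follows from the Borel--Cantelli lemma.
\item[(E2)] If $\beta\colon V\times X\to\R$ is an additive cocycle with each $\beta(t,\cdot)$ in $L^p(X)$ for some $p>r$, then $\beta(t,x)=\chi_x(t)+o(|t|)$ for almost every $x$. Here $\chi_x(t)$ is the conditional expectation of $\beta(t,\cdot)$ with respect to the invariant sets, and $\chi_x\in V^*$. This is the ergodic theorem of D. Boivin and Y. Derriennic \cite{BD}.
\end{enumerate}
For $h\in H$ and $t\in V$, the cocycle identity gives
\begin{equation}\label{equivariance eq}
c(hth\inv,h\omega)\,c(h,\omega)=c(h,t\omega)\,c(t,\omega),
\end{equation}
and $|c(h,t\omega)|=o(|t|)$ by (E1). So the $V$-orbit of $h(\omega,x)$ is that of $(\omega,x)$, reparametrized by $h$ and perturbed by elements of sublinear length. This is why the asymptotic invariants defined below are $H$-equivariant.

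\begin{exa}\label{trivial flat}
If $\Gamma$ has a normal subgroup $V\cong\Z^r$ of finite index, take $H=\Gamma$, let $\Omega$ be a point, and put $c(h,\omega)=h$.
\end{exa}

\begin{exa}[The Weyl flat]\label{weyl flat}
Let $\Gamma\leqslant G$ be a higher rank lattice, with Cartan decomposition $G=KAK$, and let $m$ be the Haar probability measure on $\Omega=G/\Gamma$. Fix a right-invariant Riemannian metric $d_G$ and a Borel Dirichlet domain $\mathcal D$ centered at $1$. For $y\in G$ define $[y]\in\Gamma$ by $y\in\mathcal D[y]$, and put
$$
c(g,y\Gamma)=[gy][y]\inv\qquad(g\in G).
$$
Let $\dep(\omega)$ be the distance from $\omega$ to the identity coset. The word metric on $\Gamma$ is quasi-isometric to the restriction of $d_G$ by \cite{LMR}, so
\begin{equation}\label{depth eq}
|c(g,\omega)|\leqslant C\big(1+d_G(g,1)+\dep(\omega)\big).
\end{equation}
The function $\dep$ has exponential tails \cite{KM}, and hence lies in every $L^p$ with $p<\infty$.

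Let $V\leqslant A$ be a lattice invariant under the Weyl group. It is ergodic on $\Omega$ by Moore's theorem. Like any compact Lie group, $N_K(A)$ has a finite subgroup meeting all its components. Let $H$ be generated by this subgroup and $V$. This defines a flat in which $H$ acts on $V^*$ as the Weyl group. \emph{For a higher rank lattice we always use this flat.}
\end{exa}

\begin{lemma}\label{weyl lemma}
For the Weyl flat, $V^*$ is an absolutely irreducible representation of $H$ of dimension at least two. If $\chi\in V^*$ and $h^2\chi=\chi$ for all $h\in H$, then $\chi=0$.
\end{lemma}

\begin{proof}
The first statement is standard for irreducible root systems. The vectors fixed by all squares form an invariant subspace. It is proper, because the Weyl group has an element of order at least three.
\end{proof}

\subsection{Two facts from plane topology}

\begin{lemma}\label{loop lemma}
Let $T$ be a homeomorphism of the plane without fixed points, and let $(f_s)_{s\in\S^1}$ be a loop of homeomorphisms commuting with $T$. For any two or three distinct points $z_i$, the pure braid $s\mapsto(f_s(z_i))_i$ is trivial.
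\end{lemma}

\begin{proof}
For the pair $(z,Tz)$, the loop lies in the graph of $T$, which is a contractible subset of the configuration space. The configuration space is connected, so the braid of every pair is trivial. The braid of a triple is central in the pure braid group, as one sees by applying $(f_s)$ to any other loop of triples. It is therefore a power of the full twist, and forgetting a strand shows that the exponent is zero.
\end{proof}

\begin{lemma}\label{prime end lemma}
Let a higher rank lattice $\Gamma$ act on $\S^2$ by orientation preserving homeomorphisms, leaving invariant a simply connected domain $U$ with more than one boundary point. Then a finite index subgroup of $\Gamma$ fixes $\partial U$ pointwise. If $\Gamma$ fixes a prime end of $U$, then $\Gamma$ itself fixes $\partial U$ pointwise.
\end{lemma}

\begin{proof}
By Carath\'eodory's theory, $\Gamma$ acts on the circle of prime ends of $U$, preserving orientation. Every such action of a higher rank lattice on the circle has finite image \cite[Theorem 1.5]{DH}, and so is trivial if it has a fixed point. An element that fixes all prime ends fixes all accessible points of $\partial U$, and these are dense in $\partial U$.
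\end{proof}


\section{Linear growth and invariant measures}\label{growth sec}

Suppose that $\Gamma$ acts by homeomorphisms on a compact metrizable space $Z$. A \emph{length cocycle} is a continuous function $Q\colon\Gamma\times Z\to[0,\infty)$ such that
$$
Q(\gamma'\gamma,x)\leqslant Q(\gamma',\gamma x)+Q(\gamma,x)\quad\text{and}\quad Q(\gamma\inv,\gamma x)=Q(\gamma,x).
$$
The function $L(\gamma)=\max_xQ(\gamma,x)$ is symmetric and subadditive. We call $Q$ \emph{sublinear} if $L(\gamma)=o(|\gamma|)$. Given a flat, put
$$
\lambda(t)=\int L(c(t,\omega))\,dm(\omega).
$$
For $\mu\in\E(Z)$ and $a\in V$, the limit of $\frac1nQ(c(na,\omega),x)$ exists $\mu$-almost everywhere by Kingman's theorem. It is $V$-invariant by \eqref{equivariance eq}, hence constant. We call it the \emph{drift} of $\mu$ along $a$. The goal of this section is the following.

\begin{prop}\label{growth prop}
Let $Q$ be a length cocycle for a higher rank lattice. If every $\mu\in\E(Z)$ has zero drift along every $a\in V$, then $Q$ is sublinear.
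\end{prop}

For the derivative cocycle of a smooth action, the corresponding statement is the main technical theorem of \cite{BFH2}. Since we need it for length cocycles, we give a direct proof. It consists of two lemmas, the first of which is a standard argument valid for any flat.

\begin{lemma}\label{measure lemma}
Let $a\in V$. If $\lim_n\lambda(na)/n>0$, then some $\mu\in\E(Z)$ has positive drift along $a$.
\end{lemma}

\begin{proof}
Let $s$ be the limit and write $Q_n(\omega,x)=Q(c(na,\omega),x)$. The probability measures on $\Omega\times Z$ projecting to $m$ form a weak$^*$ compact convex subset of the dual of $L^1(\Omega;C(Z))$. Let $\mathcal K$ be the closed convex subset of $a$-invariant measures $\nu$ with $\int Q_k\,d\nu\geqslant sk$ for all $k\geqslant1$.

Choose measurably a point $x_n(\omega)$ maximizing $Q_n(\omega,\cdot)$. Push $m$ to the graph of $x_n$, and let $\nu_n$ be the average of the images of this measure under $0,a,\ldots,(n-1)a$. Cut $[0,n]$ into blocks of length $k$ and average over the $k$ possible offsets. By subadditivity,
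$$
\lambda(na)\leqslant\frac nk\int Q_k\,d\nu_n+O_k(1).
$$
So every limit point of $(\nu_n)$ lies in $\mathcal K$.

If $\nu\in\mathcal K$ and $t\in V$, then \eqref{equivariance eq} gives $\int Q_k\,d(t\nu)\geqslant sk-2\lambda(t)$ for all $k$. The left side is subadditive in $k$, so it is in fact at least $sk$. Thus $V$ preserves $\mathcal K$, and has a fixed point there by the Markov--Kakutani theorem. Almost every ergodic component of this measure projects to $m$, as $V$ is ergodic on $\Omega$. By Kingman's theorem the drifts of the components have average at least $s$.
\end{proof}

The idea of the second lemma is that any two points of the symmetric space lie near a random flat that is equidistributed outside a ball of comparable size. In higher rank one can travel from one point to the other by going around this ball.

\begin{lemma}\label{typical lemma}
Let $L\geqslant0$ be a symmetric, subadditive function on a higher rank lattice. If $\lambda(na)=o(n)$ for every $a\in V$, then $L(\gamma)=o(|\gamma|)$.
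\end{lemma}

\begin{proof}
We use the notation of Example \ref{weyl flat} and write $A$ multiplicatively. The formula for $\lambda$ defines a subadditive, locally bounded function on $G$, so $\lambda(t)=o(|t|)$ on all of $A$. For $x,y\in G$ put $\delta(x,y)=L([x][y]\inv)$. This function is symmetric and right $\Gamma$-invariant, it satisfies the triangle inequality, and $\delta(gy,y)=L(c(g,y\Gamma))$. By \eqref{depth eq}, for each compact $B\subseteq G$ there is $R_B\in L^2(m)$ with
\begin{equation}\label{local eq}
\delta(gy,y)\leqslant R_B(y\Gamma)\qquad\text{for all }g\in B,\ y\in G.
\end{equation}
We also use exponential mixing \cite{KS, KM}. There are $\kappa>0$ and a Sobolev norm $\norm\cdot_j$, formed from the $L^2$ norms of derivatives of order at most $j$ along $G$, such that
\begin{equation}\label{mixing eq}
\Big|\int\phi(\omega)F(t\omega)\,dm-\int\phi\,dm\int F\,dm\Big|\leqslant Ce^{-\kappa|t|}\norm\phi_j\norm F_j
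\end{equation}
for all smooth vectors $\phi,F\in L^2(m)$ and all $t\in A$.

\smallskip
\emph{Smoothing the cocycle.} Fix $\epsilon>0$ and let $B$ be the closed unit ball of $G$. Choose $k$ so large that $\lambda(t)+2\int R_B\,dm\leqslant\epsilon k$ for all $t\in A$ with $|t|\leqslant k$. Let $\psi$ be a smooth probability density on $G$ whose support is contained in $t\inv Bt$ for all these $t$, and set
$$
F_t(\omega)=\int\psi(u)\Big(L(c(t,u\omega))+R_B(u\omega)+R_B(tu\omega)\Big)\,du .
$$
The triangle inequality along $y,uy,tuy,ty$ shows that $\delta(ty,y)\leqslant F_t(y\Gamma)$. Moreover, for $|t|\leqslant k$ we have $\int F_t\,dm\leqslant\epsilon k$, and the norms $\norm{F_t}_j$ are bounded.

\smallskip
\emph{A random flat.} Let $A^+$ be a closed Weyl chamber, $N$ the maximal unipotent subgroup that it expands, and $P$ the opposite minimal parabolic subgroup. The maps $n\mapsto a\inv na$ on $N$ and $p\mapsto apa\inv$ on $P$ send compact sets into compact sets, uniformly for $a\in A^+$. Multiplication in either order is a diffeomorphism from $P\times N$ to an open subset of $G$. Choose $p,p'\in P$ and $n,n'\in N$ independently at random, according to fixed smooth densities with compact support.

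Given $\gamma\in\Gamma$, write $k_2\gamma=ak_1$ with $k_i\in K$ and $a\in A^+$. Then $|a|=O(|\gamma|)$, and $|a|\to\infty$ as $|\gamma|\to\infty$. Define
$$
y=p\,(a\inv na)\,k_1,\qquad y^-=n'y,\qquad y^+=p'ay=p'(apa\inv)\,n\,k_2\gamma .
$$
The following hold with constants independent of $\gamma$ and $\epsilon$.
\begin{enumerate}[(a)]
\item The points $y$, $y^-$ and $y^+\gamma\inv$ lie in a fixed compact set.
\item The laws of $y^-\Gamma$ and $y^+\Gamma$ have bounded densities with respect to $m$. For $y^-$, condition on $n$ and use that $n'p$ has bounded density on $G$. For $y^+$, condition on $p$ and argue in the same way.
\item The law of $y\Gamma$ has a smooth density $\phi$ with $\norm\phi_j\leqslant Ce^{\kappa'|a|}$. Indeed, conjugation by $a$ changes the density of $n$ and its derivatives by at most exponential factors.
\end{enumerate}

\smallskip
\emph{Going around.} Let $M=\max(2,4\kappa'/\kappa)$ and choose $b\in A^+$ with $|b|=M|a|$. We bound $L(\gamma)=\delta(1,\gamma)$ by the expected $\delta$-length of the chain
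$$
1,\quad y^-,\quad b\inv y^-,\quad b\inv y,\quad bay,\quad by^+,\quad y^+,\quad\gamma .
$$
The first and last steps are bounded, by (a). By (b), the second and sixth have expectation $O(\lambda(b^{\pm1}))=o(|a|)$. The third and fifth are left multiplications by $b\inv n'^{-1}b$ and $bp'b\inv$, which lie in a fixed compact set. As $b^{\pm1}y^\pm\Gamma$ have bounded densities, these steps have bounded expectation by \eqref{local eq}.

It remains to consider the fourth step. Since $\dim A\geqslant2$, for $|a|$ large there is a sequence $b\inv=t_0,t_1,\ldots,t_I=ba$ in $A$ with
$$
|t_i|\geqslant|b|/2,\qquad|t_{i+1}t_i\inv|\leqslant k,\qquad I\leqslant5|b|/k .
$$
By \eqref{mixing eq} and (c), the expectation of $\delta(t_{i+1}y,t_iy)$ is at most
$$
\int\phi(\omega)F_{t_{i+1}t_i\inv}(t_i\omega)\,dm\leqslant\epsilon k+O_k\big(e^{\kappa'|a|-\kappa|b|/2}\big),
$$
which is less than $2\epsilon k$ for $|a|$ large. Altogether $L(\gamma)\leqslant10\epsilon M|a|+o(|a|)$. As $M$ does not depend on $\epsilon$, this proves the lemma.
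\end{proof}

Proposition \ref{growth prop} follows at once from the two lemmas.


\section{Actions on the annulus}\label{annulus sec}

In this section $\Gamma$ is any finitely generated group with a flat. Let $\theta$ be the first coordinate on $\R^2$, let $T$ be the translation by $(1,0)$, and let $\mathcal A=\R^2/\langle T\rangle$ be the open annulus. An action of $\Gamma$ on $\mathcal A$ has \emph{bounded twist} if each element has a lift that is joined to the identity by an isotopy commuting with $T$ and changing $\theta$ by a bounded amount. Fix such an action, and choose these lifts and isotopies with bound $O(|\gamma|)$. Given $\omega\in\Omega$ and $h\in H$, let $f_h$ denote the chosen lift of $c(h,\omega)$.

For $x,x'\in\mathcal A$ with lifts $z,z'$, and $\gamma\in\Gamma$ with lift $\tilde\gamma$, the number
$$
\Delta(\gamma;x,x')=\big(\theta(\tilde\gamma z)-\theta(z)\big)-\big(\theta(\tilde\gamma z')-\theta(z')\big)
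$$
is independent of all the lifts. It defines an additive cocycle over $\mathcal A\times\mathcal A$. Let $\mu,\mu'\in\E(\mathcal A)$. By (E2), for almost every pair there is $\chi_{\omega,x,x'}\in V^*$ with
\begin{equation}\label{relative eq}
\theta(f_tz)-\theta(f_tz')=\chi_{\omega,x,x'}(t)+o(|t|).
\end{equation}
This functional is almost everywhere constant. Indeed, $\chi_{\omega,x,x'}=\chi_{\omega,x,x''}-\chi_{\omega,x',x''}$, and after integrating in $x''$ against $\mu^\omega$ the two terms become invariant functions of $(\omega,x)$ and of $(\omega,x')$. Call the constant $\chi(\mu,\mu')$. We have
$$
\chi(\mu,\mu')+\chi(\mu',\mu'')=\chi(\mu,\mu'')\quad\text{and}\quad\chi(h\mu,h\mu')=h\chi(\mu,\mu').
$$

\begin{prop}\label{annulus prop}
For all $\mu,\mu'\in\E(\mathcal A)$ and $h\in H$, we have $h^2\chi(\mu,\mu')=\chi(\mu,\mu')$. In particular, if $\Gamma$ is a higher rank lattice, then $\chi(\mu,\mu')=0$.
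\end{prop}

Fix $\nu\in\E(\mathcal A)$ and let $\chi_\mu$ be the average of $\chi(\mu,h\nu)$ over $h\in H/V$. Then $\chi(\mu,\mu')=\chi_\mu-\chi_{\mu'}$ and $\chi_{h\mu}=h\chi_\mu$. So we must show that $h^2\chi_\mu=\chi_\mu$. Call three measures \emph{independent} if their functionals are affinely independent in $V^*$.

\subsection{An order on moving points}

Fix a typical $\omega$, and two or three points $z_i\in\R^2$ lifting typical points of measures with distinct functionals $\chi_i$. For $s,t\in V$, an isotopy from $f_s$ to $f_t$ commuting with $T$ gives a path of configurations from $(f_sz_i)_i$ to $(f_tz_i)_i$. By Lemma \ref{loop lemma}, its homotopy class does not depend on the isotopy. If the $\theta$-coordinates are distinct at both ends, we regard this class as an element of the braid group, numbering the strands from left to right.

When $t-s$ belongs to a fixed finite set, (E1) lets us choose the isotopy so that differences of $\theta$-coordinates change by $o(|t|)$. (A change of lift is realized by a horizontal translation, which does not affect differences.) Together with \eqref{relative eq}, this has the following consequence.
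\begin{enumerate}
\item[($*$)] Let $a,b\in V\setminus\{0\}$ both satisfy some given strict inequalities of the form $\chi_i<\chi_j$. For $n$ large, there is an isotopy from $f_{na}$ to $f_{nb}$ during which, for each of these inequalities, the $i$th point stays strictly to the left of the $j$th. The same holds from $f_{na}$ to $f_{(n+1)a}$.
\end{enumerate}
To see this, follow a lattice path at bounded distance from the segment joining the two parameters. Along it, the relevant differences of $\theta$-coordinates are at least a fixed multiple of $n$.

For two points $z_1,z_2$, choose $a,b\in V$ with $\chi_1(a)<\chi_2(a)$ and $\chi_1(b)>\chi_2(b)$. For $n$ large, the braid from $f_{na}$ to $f_{nb}$ is an odd power of the clockwise half twist. By ($*$) the exponent does not depend on $n$, $a$ or $b$, and we denote it by $w(z_1,z_2)$. Reversing the path gives $w(z_2,z_1)=-w(z_1,z_2)$. Write
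$$
z_1\succ z_2\quad\Longleftrightarrow\quad w(z_1,z_2)>0 .
$$
Informally, $z_1$ passes above $z_2$. This relation is unchanged when $T$ is applied to both points. By \eqref{equivariance eq}, it is also unchanged when $(\omega,z_1,z_2)$ is replaced by $(h\omega,f_hz_1,f_hz_2)$ for $h\in H$.

\begin{lemma}\label{braid lemma}
Suppose $\chi_1,\chi_2,\chi_3$ are affinely independent. If $z_1\succ z_2$ and $z_2\succ z_3$, then $z_1\succ z_3$.
\end{lemma}

\begin{proof}
Each of the six cones $C_{ijk}=\{\chi_i<\chi_j<\chi_k\}$ contains a point of $V$. Using large multiples of these points, travel from $C_{123}$ to $C_{321}$ in two ways: through $C_{213}$ and $C_{231}$, and through $C_{132}$ and $C_{312}$. By ($*$), at each step one point stays to one side of the other two, so the braid is a power of one of the clockwise half twists $\sigma_1,\sigma_2$. With $p=w(z_1,z_2)$, $q=w(z_1,z_3)$ and $u=w(z_2,z_3)$, we obtain
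$$
\sigma_1^p\sigma_2^q\sigma_1^u=\sigma_2^u\sigma_1^q\sigma_2^p .
$$
Apply the representation $\sigma_1\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $\sigma_2\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ and compare upper right entries. This gives $p+u-pqu=q$, that is,
$$
q(1+pu)=p+u.
$$
If $p$ and $u$ are positive, then so is $q$.
\end{proof}

We now return to the annulus. Put $s(x_1,x_2)=1$ if $z_1\succ z_2$ for all lifts $z_i$ of $x_i$, put $s(x_1,x_2)=-1$ if $z_2\succ z_1$ for all lifts, and put $s(x_1,x_2)=0$ otherwise. This function also depends on $\omega$. It is antisymmetric and $H$-invariant. We abbreviate $s(x_i,x_j)$ to $s_{ij}$.

\begin{lemma}\label{sign lemma}
Let $\mu_1,\mu_2,\mu_3$ be independent. For almost every triple,
\begin{enumerate}[(i)]
\item if $s_{12}\geqslant0$, then $s_{13}\geqslant s_{23}$;
\item $s_{12}$ and $s_{23}$ are not both zero.
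\end{enumerate}
\end{lemma}

\begin{proof}
If $s_{12}\geqslant0$, then by $T$-invariance every lift $z_2$ admits a lift $z_1$ with $z_1\succ z_2$. So (i) follows from Lemma \ref{braid lemma}.

Suppose $s_{12}=0$, so that the sign of $w(T^kz_1,z_2)$ is a nonconstant function of $k\in\Z$. We claim that it is almost surely not monotone. Where it is monotone, its unique sign change singles out a pair of lifts $(z_1,z_2)$ up to simultaneous translation. Then $\theta(z_1)-\theta(z_2)$ is a well defined measurable function on an invariant set of pairs. By \eqref{relative eq}, it tends to infinity along the forward orbit of any $a\in V$ with $\chi_1(a)>\chi_2(a)$. By Poincar\'e recurrence the invariant set is null, as claimed.

Thus the sign changes in both directions. If also $s_{23}=0$, then for a fixed lift $z_2$ we can choose lifts $z_1$ and $z_3$ with
$$
z_1\succ z_2\succ Tz_1\qquad\text{and}\qquad Tz_3\succ z_2\succ z_3 .
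$$
Lemma \ref{braid lemma} gives $z_1\succ z_3$ and $Tz_3\succ Tz_1$, contradicting $T$-invariance.
\end{proof}

\subsection{An order on measures}

For measures with distinct functionals, write $\mu_1\succ\mu_2$ if $s_{12}=1$ for almost every pair. This relation is $H$-invariant, and by Lemma \ref{sign lemma}(i) it is transitive on independent triples.

\begin{lemma}\label{comparable lemma}
Let $\mu_1,\mu_2,\mu_3$ be independent. If $\mu_1$ and $\mu_2$ are incomparable, then $\mu_2$ and $\mu_3$ are comparable.
\end{lemma}

\begin{proof}
For $i=1,2$, the integral $\int s_{i3}\,d\mu_3^\omega(x_3)$ is an invariant function of $(\omega,x_i)$, hence a constant $e_i$. By incomparability, the sets $\{s_{12}\geqslant0\}$ and $\{s_{21}\geqslant0\}$ both have positive measure. So Lemma \ref{sign lemma}(i) gives $e_1\geqslant e_2\geqslant e_1$.

For almost every $(\omega,x_1,x_2)$, the function $s_{13}-s_{23}$ of $x_3$ therefore has integral zero, and by the same lemma it does not change sign. Hence $s_{13}=s_{23}$ almost everywhere. Given $(\omega,x_3)$, the points $x_1$ and $x_2$ are independent random variables, so this common value depends only on $(\omega,x_3)$. It is constant by ergodicity of $\mu_3$, and nonzero by Lemma \ref{sign lemma}(ii) applied to $\mu_1,\mu_3,\mu_2$.
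\end{proof}

\begin{proof}[Proof of Proposition \ref{annulus prop}]
Suppose $h^2\chi_\mu\neq\chi_\mu$, so that the orbit of $\chi_\mu$ under $h$ has $k\geqslant3$ points. Put $\mu_i=h^i\mu$. The orbit lies on a sphere, so $\mu_i,\mu_j,\mu_l$ are independent whenever $i,j,l$ are distinct modulo $k$.

The element $h$ carries the pair $(\mu_0,\mu_1)$ to $(\mu_1,\mu_2)$. By Lemma \ref{comparable lemma}, both pairs must therefore be comparable. Replacing $h$ by $h\inv$ if necessary, we have $\mu_i\succ\mu_{i+1}$ for all $i$, and hence $\mu_i\succ\mu_{i+2}$. It follows by induction that $\mu_0\succ\mu_j$ for every $j>0$ not divisible by $k$: use transitivity to pass from $j$ to $j+1$, or to $j+2$ when $j\equiv-1\pmod k$.

Choose $n>0$ with $h^n\in V$. Then $k$ divides $n$ and $\mu_{n-1}=\mu_{-1}$. So $\mu_0\succ\mu_{-1}\succ\mu_0$, which is impossible. The statement about lattices follows from Lemma \ref{weyl lemma}.
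\end{proof}

\subsection{The closed annulus}

Let $\A=\R/\Z\times[0,1]$ and let $\Gamma\to\Homeo_0(\A)$ be a homomorphism. Extend the action to $\mathcal A$ by repeating the action of each boundary circle on all horizontal circles beyond it. The extension has bounded twist. Consider the length cocycle $Q=|\Delta|$ on $Z=\A\times\A$. By Theorem \ref{militon thm},
\begin{equation}\label{annulus norm eq}
\norm\gamma\leqslant CL(\gamma)+C.
\end{equation}
Let $\nu\in\E(Z)$ have marginals $\mu,\mu'\in\E(\A)$. Using the chosen lifts, $\Delta(c(a,\omega);x,x')$ is the difference of an integrable function of $(\omega,x)$ and one of $(\omega,x')$. Its integral thus depends only on the marginals, and equals $\chi(\mu,\mu')(a)$. By (E2), the drift of $\nu$ along $a$ is $|\chi(\mu,\mu')(a)|$.

\begin{proof}[Proof of Theorem \ref{main thm} for the annulus]
All drifts vanish by Proposition \ref{annulus prop}. Apply Proposition \ref{growth prop} and \eqref{annulus norm eq}.
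\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian thm}]
Use the flat of Example \ref{trivial flat}. Suppose that $h^2$ does not commute with $t\in V$, and let $a=h^2th^{-2}-t\neq0$. For any homomorphism $\rho\colon\Gamma\to\Homeo_0(\A)$, Proposition \ref{annulus prop} shows that all drifts along $a$ vanish. By Lemma \ref{measure lemma} and \eqref{annulus norm eq}, $\norm{\rho(na)}=o(n)$. Since $a$ is undistorted in $\Gamma$, the map $\rho$ is not a quasi-isometric embedding.

This applies to $\Z^2\rtimes\Z$ with $V=\Z^2\times3\Z$. That group is poly-$\Z$, hence left-orderable, so it acts faithfully on $[0,1]$ by increasing homeomorphisms. It therefore embeds in $\Homeo_0(\A)$.
\end{proof}


\section{Surfaces of higher genus}\label{genus sec}

From now on $\Gamma$ is a higher rank lattice. In this section $S=\HH^2/\pi$ is a closed orientable hyperbolic surface and $\Gamma\to\Homeo_0(S)$ is a homomorphism. Each element of $\Homeo_0(S)$ has a unique lift commuting with $\pi$, obtained by lifting an isotopy. So $\Gamma$ acts on $\HH^2$, with $d(z,\gamma z)=O(|\gamma|)$ uniformly in $z$. This action extends by the identity to the circle at infinity. As before, $f_t$ denotes the lift of $c(t,\omega)$.

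\subsection{Tracking geodesics}

Say that $\mu\in\E(S)$ \emph{moves} if it has positive drift along some $a\in V$ for the length cocycle $d(z,\gamma z)$. For a single homeomorphism, the geodesics in the next lemma are the tracking geodesics of \cite{Le, GGL}.

\begin{lemma}\label{tracking lemma}
If $\mu$ moves, there is a nonzero $\chi\in V^*$ such that, for $\mu$-almost every $(\omega,x)$ and each lift $z$ of $x$, some unit speed geodesic $\ell$ satisfies
\begin{equation}\label{tracking eq}
d\big(f_tz,\ell(\chi(t))\big)=o(|t|).
\end{equation}
The closure $\Lambda_\mu$ of the $\pi$-orbit of $\ell$ in the space of geodesics is almost everywhere constant. For $h\in H$, the measure $h\mu$ moves, with functional $h\chi$, and $\Lambda_{h\mu}=\Lambda_\mu$.
\end{lemma}

\begin{proof}
Let $a$ be a direction of positive drift. Recording which translate of a fundamental domain contains $f_{na}z$ gives an integrable cocycle with values in $\pi\leqslant\PSL_2(\R)$ and positive Lyapunov exponent. By Oseledets' theorem, $f_{na}z$ converges to two distinct points at infinity as $n\to\pm\infty$. Let $\ell$ be the geodesic joining them, oriented toward the forward limit and parametrized from the projection of $z$.

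For fixed $t$ we have $d(f_{na+t}z,f_{na}z)=o(n)$, so $(t\omega,f_tz)$ determines the same oriented geodesic. We thus obtain two additive cocycles over $\mu$: the signed distance between the projections of $z$ and $f_tz$ to $\ell$, and the difference $d(f_tz,\ell)-d(z,\ell)$. Both are $O(|c(t,\omega)|)$. By (E2), each is a constant linear functional plus $o(|t|)$. The second functional is zero, because the second cocycle is bounded below as a function of $t$. Taking $\chi$ to be the first gives \eqref{tracking eq}, and $\chi(a)>0$.

The closure of $\pi\ell$ is an invariant measurable function of $(\omega,x)$, hence constant. The last assertion follows from \eqref{equivariance eq}.
\end{proof}

\begin{lemma}\label{lamination lemma}
There is a closed, nowhere dense set $\Lambda\subseteq S$ that contains the projections of all geodesics of $\Lambda_\mu$, for every moving measure $\mu$.
\end{lemma}

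\begin{proof}
We claim that no geodesic of $\Lambda_\mu$ crosses one of $\Lambda_{\mu'}$, for any two moving measures, possibly equal. By Lemmas \ref{weyl lemma} and \ref{tracking lemma}, we may replace $\mu'$ by a translate and assume that the functionals $\chi,\chi'$ are linearly independent. Crossing is an open condition. So if the claim fails, almost every pair has lifts $z,z'$ whose geodesics $\ell,\ell'$ cross. Parametrize these from their intersection point.

Choose $a,b\in V$ such that $\chi$ and $\chi'$ remain independent on their span. Let $t$ travel around the parallelogram with vertices $n(\pm a\pm b)$ in steps $\pm a,\pm b$, and join consecutive maps $f_t$ by $\pi$-equivariant isotopies moving points a distance $o(n)$. This gives a loop of homeomorphisms. By Lemma \ref{loop lemma}, it carries $(z,z')$ around a trivial braid.

On the other hand, $\ell(\chi(t))$ and $\ell'(\chi'(t))$ are at distance at least a fixed multiple of $n$ along the parallelogram. So, by \eqref{tracking eq}, for $n$ large our braid is homotopic to the loop $t\mapsto\big(\ell(\chi(t)),\ell'(\chi'(t))\big)$. In the disc model, the map $(s,s')\mapsto\ell(s)-\ell'(s')$ has exactly one zero, which is nondegenerate. So this loop has winding number $\pm1$, a contradiction.

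It follows that the closure of the union of the $\Lambda_\mu$ projects to a geodesic lamination $\Lambda$ of $S$, possibly empty. Geodesic laminations are nowhere dense \cite{CB}.
\end{proof}

\subsection{Global fixed points}

Choose a nonzero Lipschitz function $\varphi\colon S\to[0,1]$ vanishing on $\Lambda$. For $x,y\in\HH^2$, let $q(x,y)$ be the integral of the lift of $\varphi$ along the geodesic segment $[x,y]$. The function $q$ is continuous, symmetric, $\pi$-invariant and bounded by $d$. There is a constant $D$ such that
\begin{equation}\label{triangle eq}
q(x,z)\leqslant q(x,y)+q(y,z)+D.
\end{equation}
Indeed, the inscribed circle divides the sides of a triangle into three pairs of segments of equal length. In each pair, the points at distance $s$ from the points of tangency are at distance $O(e^{-s})$ from each other. So the two integrals differ by a bounded amount. (Compare the quasimorphisms of \cite{BG}.)

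\begin{lemma}\label{transverse lemma}
We have $\sup_zq(z,\gamma z)=o(|\gamma|)$.
\end{lemma}

\begin{proof}
By \eqref{triangle eq}, $q(z,\gamma z)+D$ is a length cocycle on $S$. A measure that does not move has zero drift for it, since $q\leqslant d$. If $\mu$ moves, then $q$ vanishes on pairs of points of $\ell$, so \eqref{tracking eq} and \eqref{triangle eq} give $q(z,f_tz)=o(|t|)$. Now apply Proposition \ref{growth prop}.
\end{proof}

We next convert this estimate into an invariant continuum. The construction is in the spirit of Birkhoff's, and of the stable sets at infinity used in rotation theory \cite{KT}.

\begin{prop}\label{essential prop}
Let $W\subseteq S$ be open and connected, with $\pi_1(W)\to\pi_1(S)$ surjective. Then $W$ contains a point fixed by $\Gamma$.
\end{prop}

\begin{proof}
Let $B_n$ be the closed ball of radius $n$ about a point $o\in\HH^2$. By Lemma \ref{transverse lemma} and \eqref{triangle eq}, the function
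$$
(\gamma,y)\mapsto q(o,\gamma y)-|\gamma|/n
$$
attains its maximum on $\Gamma\times B_n$, say at $(\gamma_n,y_n)$. Choose $g_n\in\pi$ so that $p_n=g_n\gamma_ny_n$ lies in a fixed compact set, and put $o_n=g_no$ and $C_n=g_n\gamma_nB_n$. Since $\Gamma$ commutes with $\pi$, maximality gives
\begin{equation}\label{maximal eq}
q(o_n,\gamma y)\leqslant q(o_n,p_n)+|\gamma|/n\qquad\text{for all }\gamma\in\Gamma,\ y\in C_n.
\end{equation}
The continuum $C_n$ contains $p_n$. Its diameter tends to infinity, because the number of its points in a single $\pi$-orbit does. Pass to a subsequence so that, in the closed disc $\overline{\HH^2}$, we have $p_n\to p$, $o_n\to\zeta$, and $C_n\to C$ in the Hausdorff topology. Then $C$ is a continuum joining $p\in\HH^2$ to the circle at infinity.

Closed geodesics are dense, so one of them meets $\{\varphi>0\}$. Let $\eta\neq\zeta$ be an endpoint of a lift of it. The integral of $\varphi$ along the ray from $p$ to $\eta$ is infinite, so $q(p,y)\to\infty$ as $y\to\eta$. Also, there is $R$ such that $[o_n,y]$ passes within $R$ of $p_n$ whenever $n$ is large and $y$ is close to $\eta$. For such $n$ and $y$, \eqref{triangle eq} gives
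$$
q(o_n,y)\geqslant q(o_n,p_n)+q(p_n,y)-2R-2D.
$$
Hence $\eta$ has an open half-plane neighborhood $O\subseteq\overline{\HH^2}$ such that $q(o_n,y)\geqslant q(o_n,p_n)+2$ for all $y\in O\cap\HH^2$ and all large $n$. By \eqref{maximal eq}, for each $\gamma$ the set $\gamma C_n$ misses $O$ once $n$ is large. Therefore $\gamma C$ misses $O$ for every $\gamma\in\Gamma$.

The union of the circle at infinity with the closure of $\Gamma C$ is an invariant continuum. Let $U$ be the component of its complement that contains $O\cap\HH^2$. Then $U$ is simply connected and $p\notin U$. As $\Gamma$ fixes $\eta$, it preserves $U$ and fixes the prime end at $\eta$. Extend the action to $\S^2$ by the identity outside the disc. By Lemma \ref{prime end lemma}, $\Gamma$ fixes $\partial U$ pointwise.

Suppose now that $W$ contains no fixed point. Its preimage $\tilde W\subseteq\HH^2$ is connected and $\pi$-invariant, meets $O$, and misses $\partial U$. So $\tilde W\subseteq U$. But $\tilde W$ contains an equivariant image of a Cayley graph of $\pi$. Following a large circle about $p$ within bounded distance, we find a loop in $\tilde W$ that winds around $p$. This is impossible, since $U$ is simply connected and does not contain $p$.
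\end{proof}

Proposition \ref{essential prop} holds for every action on every closed hyperbolic surface. Applying it to auxiliary surfaces gives a stronger conclusion. Let $F\subseteq S$ be the set of points fixed by $\Gamma$.

\begin{cor}\label{cyclic cor}
For each component $W$ of $S\setminus F$, the image of $\pi_1(W)$ in $\pi$ is trivial or cyclic.
\end{cor}

\begin{proof}
The image is the stabilizer of a component $\tilde W$ of the preimage of $W$. If it is not cyclic, it contains a free group of rank two. That group has a finite index subgroup $\pi'$ for which the finite type surface $\HH^2/\pi'$ has genus at least two. Let $\Sigma$ be the closed surface obtained by adding a point at each end of $\HH^2/\pi'$. The lifted isotopies descend to $\HH^2/\pi'$ and move points a bounded distance, so they extend to $\Sigma$. We get a homomorphism $\Gamma\to\Homeo_0(\Sigma)$.

The set $\tilde W/\pi'\subseteq\Sigma$ is open and connected. Its fundamental group surjects onto $\pi'$, and hence onto $\pi_1(\Sigma)$. It contains no fixed point, since it projects to $W$. This contradicts Proposition \ref{essential prop}.
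\end{proof}

\subsection{Sublinear growth}

\begin{proof}[Proof of Theorem \ref{main thm} in negative Euler characteristic]
Suppose first that $S$ is closed. By Theorem \ref{militon thm} and Proposition \ref{growth prop}, it suffices to show that no $\mu\in\E(S)$ moves.

The action of $\Gamma$ on the fiber over a point of $F$ is given by a homomorphism $\Gamma\to\pi$. This homomorphism is trivial, since $\Gamma$ has finite abelianization while every nontrivial subgroup of $\pi$ surjects onto $\Z$. So $\Gamma$ fixes the preimage $\tilde F$ of $F$ pointwise. By a theorem of M. Brown and J. M. Kister \cite{BK}, an orientation preserving homeomorphism of a connected manifold preserves each complementary component of its fixed set. A component of $\HH^2\setminus\tilde F$ either contains a fixed point of a given $\gamma$, or is a complementary component of the fixed set of $\gamma$. In both cases $\gamma$ preserves it.

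Let $\mu$ be a moving measure. By ergodicity it is carried by $\Omega\times W$, for a single component $W$ of $S\setminus F$. Choose a component $\tilde W$ of the preimage of $W$. By Corollary \ref{cyclic cor}, its stabilizer lies in $\langle g\rangle$ for some nontrivial $g\in\pi$. Identify $\HH^2/\langle g\rangle$ with $\mathcal A$ using Fermi coordinates, so that $\theta$ is a multiple of the projection to the axis of $g$. Then $\Gamma$ acts on $\mathcal A$ with bounded twist. The inclusion of $\tilde W$ induces an equivariant map $W\to\mathcal A$, which sends $\mu$ to some $\hat\mu\in\E(\mathcal A)$.

Here $\theta(f_tz)-\theta(z)$ is itself a cocycle, so by (E2) it equals $\psi(t)+o(|t|)$ for some $\psi\in V^*$. For every $h\in H$, Proposition \ref{annulus prop} gives $\psi-h\psi=\chi(\hat\mu,h\hat\mu)=0$. So $\psi=0$ by Lemma \ref{weyl lemma}. The distance to the axis is a function on $\mathcal A$, so by Poincar\'e recurrence it is bounded along a subsequence of $(f_{na}z)_n$, for each $a\in V$. It follows that $\liminf_nd(z,f_{na}z)/n=0$ almost everywhere. This contradicts the assumption that $\mu$ moves. We conclude that
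\begin{equation}\label{displacement eq}
\sup_{z}d(z,\gamma z)=o(|\gamma|).
\end{equation}

If $S$ has boundary, give it a hyperbolic metric with geodesic boundary, and double both the surface and the action. The universal cover of $S$ is an invariant convex subset of that of the double. So \eqref{displacement eq} holds for $S$ as well, and Theorem \ref{militon thm} applies.
\end{proof}


\section{The torus and further questions}\label{torus sec}

\subsection{The torus}

The obstruction to lifting an action on $\T^2$ to the plane is the class of the central extension
$$
0\to\Z^2\to\Homeo_{\Z^2}(\R^2)\to\Homeo_0(\T^2)\to1,
$$
whose large scale geometry is studied in \cite{MR}. Our hypothesis serves only to remove this obstruction.

\begin{proof}[Proof of Theorem \ref{main thm} for the torus]
Let $\tilde\Gamma$ be the pullback of this extension to $\Gamma$. As $H^2(\Gamma;\R)=0$, the inclusion $\Z^2\to\R^2$ extends to a homomorphism $\tilde\Gamma\to\R^2$. Its kernel maps isomorphically onto the kernel of the induced homomorphism $\Gamma\to\R^2/\Z^2$, which has finite index. It suffices to prove the theorem for a finite index subgroup. So we may assume that $\Gamma$ acts on $\R^2$, commuting with $\Z^2$.

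\smallskip
\emph{A sublinear direction.} By (E2), each $\mu\in\E(\T^2)$ has a map $R_\mu\in\Hom(V,\R^2)$ with $f_tz-z=R_\mu(t)+o(|t|)$ almost everywhere. Every difference $R_\mu-R_{\mu'}$ has rank at most one. Otherwise, as in Lemma \ref{lamination lemma}, the vector $f_tz-f_tz'$ would wind around the origin as $t$ travels around a large parallelogram, contrary to Lemma \ref{loop lemma}.

Let $E\subseteq V^*\otimes\R^2$ be the linear span of these differences. Each $2\times2$ minor is a quadratic form vanishing on all the differences, and hence, by polarization, on $E$. So every element of $E$ has rank at most one. Since $E$ is $H$-invariant, Lemma \ref{weyl lemma} gives $E=V^*\otimes E_0$ for a subspace $E_0\subseteq\R^2$, and necessarily $\dim E_0\leqslant1$. The average of $R_{h\mu}$ over $H/V$ is invariant, hence zero, so each $R_\mu$ lies in $E$. Let $\tau$ be a nonzero linear form on $\R^2$ vanishing on $E_0$. By Proposition \ref{growth prop}, the length cocycle $|\tau(\gamma z-z)|$ is sublinear.

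\smallskip
\emph{A fixed point.} We repeat the construction of Proposition \ref{essential prop}. Let $B_n$ be a closed Euclidean ball of radius $n$, and let $(\gamma_n,y_n)$ maximize $\tau(\gamma y)-|\gamma|/n$ on $\Gamma\times B_n$. Translate $\gamma_nB_n$ by an element of $\Z^2$ to get a continuum $C_n$ in which the image $p_n$ of $\gamma_ny_n$ lies in the unit square. Then $\tau\leqslant\tau(p_n)+|\gamma|/n$ on $\gamma C_n$. A subsequential limit in $\R^2\cup\{\infty\}$ is a continuum $C$ joining a point $p\in\R^2$ to $\infty$, with $\tau\leqslant\tau(p)$ on $\Gamma C\setminus\{\infty\}$.

The closure of $\Gamma C$ is an invariant continuum. The component of its complement that contains the half-plane $\{\tau>\tau(p)\}$ is simply connected, and is invariant because each element has bounded displacement. By Lemma \ref{prime end lemma}, after passing to a finite index subgroup, $\Gamma$ fixes a point $x_0\in\T^2$.

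\smallskip
\emph{Reduction to higher genus.} Composing isotopies with translations shows that each element of $\Gamma$ is isotopic to the identity relative to $x_0$. Choose a finite cover of $\T^2\setminus\{x_0\}$ of genus at least two, and fill in its punctures to obtain a branched cover $\Sigma\to\T^2$. Lifting these isotopies gives a homomorphism $\Gamma\to\Homeo_0(\Sigma)$, which is well defined because $\pi_1(\T^2\setminus\{x_0\})$ has trivial center.

The branched cover lifts to a map $\HH^2\to\R^2$ that is Lipschitz for large distances and intertwines the lifted isotopies. Its image meets every $\Z^2$-orbit. By \eqref{displacement eq} for $\Sigma$, each $\gamma$ therefore has a lift to $\R^2$ with displacement $o(|\gamma|)$. Theorem \ref{militon thm} completes the proof.
\end{proof}

\subsection{An example and two questions}

The analogue of Theorem \ref{main thm} for $3$-manifolds is false.

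\begin{exa}\label{dim3 ex}
The group $\SL_3(\R)$ acts linearly on the quotient of $\R^3\setminus\{0\}$ by the map $v\mapsto2v$, which is $\S^2\times\S^1$. On the universal cover, the function $\log|v|$ is a quasi-isometry to $\R$. So the image of a fundamental domain under $g$ has diameter comparable to $1+\log(\norm g_{\rm op}\norm{g\inv}_{\rm op})$. In every dimension, this diameter gives an affine lower bound for the fragmentation norm \cite{MR}. By \cite{LMR}, the action of any lattice in $\SL_3(\R)$ is thus a quasi-isometric embedding in $\Homeo_0(\S^2\times\S^1)$.
\end{exa}

The proof above covers all actions on the torus that have a finite orbit, or that lift to the plane on a finite index subgroup. This leaves the following case open.

\begin{quest}
Does Theorem \ref{main thm} hold for the torus without the hypothesis on $H^2(\Gamma;\R)$, for instance for lattices in ${\rm Sp}_{2n}(\R)$?
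\end{quest}

Militon \cite{Mi} constructed annulus homeomorphisms whose powers grow sublinearly, yet faster than any prescribed sublinear function. So sublinear growth is much weaker than boundedness, and a natural next step toward the $C^0$ Zimmer conjecture is the following.

\begin{quest}
Does every homomorphism from a higher rank lattice to $\Homeo_0(S)$ have bounded image?
\end{quest}

\end{document}
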